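\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{examplethm}{Example Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Sac}{\Sigma_{\mathrm{ac}}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[Mott's principle on the strip]
{Mott's principle for one-frequency Schr\"odinger operators on the strip:
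decoupling of extended channels and analyticity of integrable
Oseledets projections}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider Schr\"odinger operators on a strip with an analytic one-frequency
potential, and ask whether extended and localized states can occur at the
same energies. Mott's argument predicts that they can only if the two kinds
of states are not coupled. We prove this for every analytic potential and
every irrational frequency: near almost every energy of the absolutely
continuous spectrum, the eigenvalue equation splits, analytically in energy
and phase, into two independent systems. One carries the extended states and
the other carries the eigenfunctions. Except when the second system is
uniformly hyperbolic, such a splitting has positive codimension. Hence for a
typical potential almost no energy of the absolutely continuous spectrum is
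an eigenvalue, whatever the phase. The same holds for an almost Mathieu chain
coupled with any nonzero strength to a free chain. The main tool is a
regularity theorem for analytic one-frequency $\GL(d,\C)$ cocycles: an
integrable Oseledets projection is analytic.
\end{abstract}

\maketitle

\section{Introduction}

This paper contains a result in spectral theory, on the coexistence of
extended and localized states, and a result in dynamics, on the regularity
of Oseledets splittings. The second is used to prove the first. We begin with
the spectral problem.

\subsection{One-frequency Schr\"odinger operators on the strip}

Let $\T=\R/\Z$, let $\alpha$ be irrational, and let $V$ be an analytic
function from $\T$ to the real symmetric $m\times m$ matrices. For each phase
$x\in\T$, define $H_x$ on $\ell^2(\Z,\C^m)$ by
\begin{equation}
(H_xu)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n .
\end{equation}
In terms of $U_n=(u_n,u_{n-1})$, the equation $H_xu=Eu$ reads
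\begin{equation}
U_{n+1}=A^E(x+n\alpha)U_n,\qquad
A^E=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}.
\end{equation}
These matrices are symplectic: $(A^E)^TJA^E=J$, where
$J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The $2m$
Lyapunov exponents therefore come in opposite pairs. For $1\le r\le m$, let
$Z_r$ be the set of real energies at which exactly $2r$ of them vanish.
Kotani and Simon \cite{KS} proved that, for almost every $x$, the multiplicity
of the absolutely continuous part of $H_x$ is $2r$ at almost every
$E\in Z_r$, and is zero at almost every energy outside $\bigcup_rZ_r$. This
union is closed, since the exponents are continuous \cite{AJS}. So it agrees
up to a null set with the almost sure absolutely continuous spectrum $\Sac$.

For $m\ge2$ there is a regime with no scalar counterpart, namely $0<r<m$.
The zero exponents produce extended states, and the positive ones might
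produce localized states at the same energies. Each $H_x$ has only countably
many eigenvalues, but they move with $x$, so the set to look at is
\begin{equation}
\EE=\{E\in\R:\ E\text{ is an eigenvalue of $H_x$ for some }x\in\T\}.
\end{equation}
We say that there is \emph{coexistence} if $\EE\cap\Sac$ is not a Lebesgue
null set.

Coexistence does happen. Take $V(x)=\mathrm{diag}(2\lambda\cos2\pi x,0)$ with
$\lambda>1$ and $\alpha$ Diophantine. The second chain is free, so
$\Sac=[-2,2]$. The first is an almost Mathieu operator. Its spectrum contains
$0$, it is pure point for almost every phase \cite{J}, and its density of
states is absolutely continuous \cite{AD}. Hence $\EE\cap[-2,2]$ is not null.

An argument going back to Mott \cite{M} says that every example should be of
this sort. A localized state which is coupled to a continuum at the same
energy ought to leak into it, so coexistence should require an exact
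decoupling. This principle is the usual justification for the notion of a
mobility edge. In quasiperiodic ladders, coexistence has been obtained in
models that can be decoupled explicitly \cite{SMC}, \cite{RD}, and the effect
of a true coupling has been studied in the physics literature, mostly
numerically \cite{LD}, \cite{LCGG}.

For random potentials, the two spectral types can be separated by averaging
over the potential at single sites \cite{JL}. A quasiperiodic potential cannot
be varied in that way. The dynamical description of the absolutely continuous
spectrum is complete, at almost every energy, when $m=1$ \cite{AK},
\cite{AFK}. For more channels, the closest works we know are those of
Ge, Jitomirskaya and You \cite{GJY} and of Wang, Xu and Zhou \cite{WXZ}. They
analyze the zero exponents when the cocycle is \emph{partially hyperbolic},
that is, when it is the continuous direct sum of a block with zero exponents
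and a uniformly hyperbolic block. The hyperbolic block then has no spectrum at
the given energy, so coexistence does not arise. Our aim is to treat the
remaining case.

\subsection{Decoupling}

For $E\in Z_r$, the \emph{neutral projection} $P^E(x)$ is the projection onto
the Oseledets space of exponent zero along the sum of the other Oseledets
spaces. A priori it is only a measurable function of $x$, defined for one
energy at a time.

\begin{defn}
A \emph{decoupling} over an open interval $I$ is a real analytic map $P$ from
$I\times\T$ to the real $2m\times2m$ matrices such that
\begin{equation}\label{dec}
P^2=P,\qquad P^TJ=JP,\qquad A^E(x)P(E,x)=P(E,x+\alpha)A^E(x).
\end{equation}
\end{defn}

The range and the kernel of $P$ are then complementary invariant symplectic
bundles. The eigenvalue equation breaks into two independent systems, for
all phases and all energies in $I$. Our main result is the following.

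\begin{thm}[Extended channels decouple]\label{main}
Let $\alpha$ be irrational, let $V$ be analytic, and let $1\le r\le m$. For
almost every $E_0\in Z_r$ there are a decoupling $P$ over an interval
$I\ni E_0$ and a set $Y\subset I\cap Z_r$, containing $E_0$ as a density
point, such that for every $E\in Y$:
\begin{enumerate}
\item $P(E,x)=P^E(x)$ for almost every $x$;
\item for every $x$, every $\ell^2$ solution of $H_xu=Eu$ satisfies
$P(E,x)U_0=0$.
\end{enumerate}
\end{thm}

In operator terms, there is a conserved quantity with rapidly decaying
matrix elements which tells the extended states from the localized ones; see
Remark \ref{conserved}.

If $E_0$ is partially hyperbolic (we include the case $r=m$), the existence
of a decoupling is no surprise, since it persists under all small
perturbations of the cocycle. We say that $V$ is \emph{degenerate} if, for
some $r$, there is a decoupling near an energy $E_0\in Z_r$ which is
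\emph{not} partially hyperbolic, with $P(E_0,\cdot)=P^{E_0}$. This notion
depends on $\alpha$. The direct sum above is an example.

\begin{cor}[Mott's principle]\label{mott}
If $V$ is not degenerate, then almost every energy in $\Sac$ is partially
hyperbolic, and there is no coexistence.
\end{cor}

\begin{proof}
Let $E_0$ be as in Theorem \ref{main}. Since $V$ is not degenerate, $E_0$ is
partially hyperbolic. An eigenfunction of any $H_x$ with eigenvalue $E_0$
would give a nonzero bounded orbit in $\ker P(E_0,\cdot)$. But the cocycle is
uniformly hyperbolic on this bundle.
\end{proof}

It remains to see that degeneracy is a real constraint. Let $\VV_h$ be the
real Banach space of potentials which extend holomorphically to $|\Im z|<h$
and continuously to the closure.

\begin{thm}\label{rare}
For every irrational $\alpha$ and every $h>0$, the degenerate potentials in
$\VV_h$ are covered by countably many real analytic hypersurfaces.\footnote{By
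a hypersurface we mean the zero set of an analytic submersion from an open
subset of $\VV_h$ to $\R$. In particular, the degenerate potentials form a
meager set.}
\end{thm}

Degeneracy can also be excluded in concrete models.

\begin{examplethm}
Let $V(x)=V_0+2\lambda\cos(2\pi x)\,bb^T$, where $V_0$ is a constant real
symmetric matrix and $b\in\R^m$ is a cyclic vector for $V_0$. Then $V$ is not
degenerate, for any $\lambda\in\R$ and any irrational $\alpha$. In particular,
for
\[
V(x)=\begin{pmatrix}2\lambda\cos2\pi x&\tau\\ \tau&0\end{pmatrix}
\]
there is no coexistence for any $\tau\neq0$.
\end{examplethm}

\subsection{Oseledets projections of $\GL(d,\C)$ cocycles}\label{cocycles}

Let $A:\T\to\GL(d,\C)$ be analytic and let $\alpha$ be irrational. We write
\[
A_n(z)=A(z+(n-1)\alpha)\cdots A(z),\qquad A_{-n}(z)=A_n(z-n\alpha)^{-1},
\]
for $n\ge0$, and denote the Lyapunov exponents by $L_1\ge\dots\ge L_d$. For
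small real $y$, let $L^k(y)$ be the sum of the $k$ largest exponents of
$A(\cdot+iy)$. It is a convex function of $y$. If $L_k>L_{k+1}$, let $P_k(x)$
be the projection onto the sum of the Oseledets spaces of $L_1,\dots,L_k$
along the sum of the others.

The cocycle is \emph{$k$-dominated} if there are a continuous invariant
splitting $\C^d=F^+\oplus F^-$ with $\dim F^+=k$, and $n\ge1$, such that
$|A_n(x)\xi^+|>|A_n(x)\xi^-|$ for all $x$ and all unit vectors
$\xi^\pm\in F^\pm(x)$. If $A(\cdot+iy)$ is $k$-dominated, we write $P_k(x+iy)$
for the projection onto $F^+$ along $F^-$. We use the following standard
facts, for which see \cite{AJS}. Domination is an open condition, and $P_k$
is holomorphic in $z$ and in any holomorphic parameter. On an interval of
heights where domination holds,
\begin{equation}\label{det}
L^k(y)=\int_\T\ln|D(x+iy)|\,dx,
\end{equation}
where $D$ is the determinant of $A|F^+$ in a holomorphic frame. As $D$ has no
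zeros, $L^k$ is affine on this interval, with slope in $2\pi\Z$.

Avila \cite{A} discovered, for $\SL(2,\C)$, that the slopes remain quantized
without domination. He deduced that a cocycle with positive exponent becomes
uniformly hyperbolic as soon as the phase leaves the real axis. We need the
extension to all dimensions, due to Avila, Jitomirskaya and Sadel.

\begin{thm}[{\cite[Theorems 1.2, 1.3 and 1.5]{AJS}}]\label{ajs}
At an irrational frequency, the Lyapunov exponents depend continuously on the
analytic cocycle, even if noninvertible matrices are allowed. If
$L_k>L_{k+1}$, then:
\begin{enumerate}
\item $A$ is $k$-dominated if and only if $L^k(y)$ is affine near $y=0$;
\item there is $t>0$ such that $A(\cdot+iy)$ is $k$-dominated for
$0<|y|\le t$.
\end{enumerate}
\end{thm}

We call $t$ \emph{admissible} for $k$ if (2) holds and $A$ is holomorphic and
invertible near $\{|\Im z|\le t\}$. The symbol $P_k$ now stands for three
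functions: a holomorphic one above the real axis, a holomorphic one below it,
and a measurable one on it. In general they do not fit together. We show that
integrability forces them to, and that this is also true for linear
combinations whose separate terms are not integrable.

\begin{thm}[Integrable projections are analytic]\label{analytic}
Let $\KK$ be a set of indices $k$ with $L_k>L_{k+1}$, and let $t$ be
admissible for all of them. Let $P=c_0+\sum_{k\in\KK}c_kP_k$, with constant
coefficients. If $\int_\T\|P(x)\|\,dx<\infty$, then $P$ is holomorphic on
$|\Im z|\le t$, after modification on a null subset of $\T$.
\end{thm}

This applies to the projection onto any sum of Oseledets spaces along the sum
of the others. For a single index it gives a criterion for domination.

\begin{cor}\label{criterion}
If $L_k>L_{k+1}$, the following are equivalent:
\begin{enumerate}
\item $A$ is $k$-dominated;
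\item $P_k$ is integrable on $\T$;
\item the function $P_k$ on $0<|\Im z|\le t$ extends holomorphically
across $\T$.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (1) implies (2), and (2) implies (3) by Theorem \ref{analytic}. If (3)
holds, the range of the extension is an invariant holomorphic bundle over an
annulus, so it has a holomorphic frame. Then \eqref{det} holds on both sides
of $\T$ with a single zero-free function $D$. So $L^k$ is affine near $0$, and
Theorem \ref{ajs} gives (1).
\end{proof}

For instance, for a nonuniformly hyperbolic $\SL(2,\C)$ cocycle, the inverse
of the angle between the Oseledets directions is never integrable. (For the
distribution of this angle over other base dynamics, see \cite{BL}.)

\subsection{Further comments}

\begin{enumerate}
\item Like the Kotani--Simon theorem, our spectral statements concern almost
every energy. They say nothing about eigenvalues confined to a fixed null
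set. If $V$ is not degenerate and the density of states is absolutely
continuous on $\Sac$, then the null set $\EE\cap\Sac$ has density of states
zero. In that case, for almost every $x$, the operator $H_x$ has no eigenvalue
in $\Sac$.
\item We do not classify the degenerate potentials. It would be interesting to
know whether a decoupling near an energy which is not partially hyperbolic
always continues to a multivalued function of all energies.
\end{enumerate}

\subsection{Outline of the paper}

Theorem \ref{analytic} is proved in section \ref{sec:analytic}. Let $q$ be a
continued fraction denominator of $\alpha$. We show that $P_k$ is continuous,
and bounded by $e^{Cq}$, outside discs whose radii add up to at most $q^{-2}$.
Since $q\cdot q^{-2}\to0$, these discs are invisible to the subharmonic
function $\ln\|P\|$. So $P$ belongs to the Smirnov class on each side of the
real axis, and integrability allows us to glue the two sides.

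Theorem \ref{main} is proved in section \ref{sec:main}. We bound the neutral
projection by the spectral density, which is integrable for almost every
energy. The gluing is expressed by equations that are holomorphic in the
energy. They hold on a set of positive measure, hence identically.

In section \ref{sec:rare} we differentiate these equations with respect to the
potential and prove Theorem \ref{rare}. The Example Theorem is proved in the
appendix.

\section{Analyticity of integrable projections: proof of Theorem
\ref{analytic}}\label{sec:analytic}

Let $q_j$ be the continued fraction denominators of $\alpha$. Recall that
$q_j\alpha$ is within $1/q_{j+1}$ of an integer, that $q_{j+2}\ge2q_j$, and
that any $q_j$ consecutive points of an orbit are $2/q_j$-dense in $\T$.

\begin{prop}\label{good}
Let $L_k>L_{k+1}$ and let $t$ be admissible. There are $0<\rho\le t$ and $C>0$
such that the following holds for every large $j$. There is a countable
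family $\DD_j$ of open discs in $\C/\Z$, whose radii add up to at most
$q_j^{-2}$, and a continuous function on
\[
G_j=\{|\Im z|\le\rho\}\setminus\bigcup\DD_j ,
\]
of norm at most $e^{Cq_j}$, which equals $P_k$ at every nonreal point and at
almost every real point of $G_j$.
\end{prop}

The proof uses Cartan estimates in the manner of \cite{GS}. As in \cite{BJ},
the scales between two very distant denominators need a separate argument.

\subsection{Lower bounds outside small discs}

Put $B=e^{-L^k(0)}\Lambda^kA$. Its two largest exponents are $0$ and
$-\gamma$, where $\gamma=L_k-L_{k+1}$, and the projection onto its top
direction is $\Lambda^kP_k$. We can recover $P_k$ from $\Lambda^kP_k$ by a
fixed linear map. Indeed $\tr(P_kX)=\tr((\Lambda^kP_k)X^{(k)})$ for every
matrix $X$, where $X^{(k)}$ is the derivation induced by $X$ on
$\Lambda^k\C^d$. So it is enough to prove Proposition \ref{good} for the top
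projection of $B$.

Set $\delta=\gamma/100$ and $\epsilon=\delta/32$. By the uniform subadditive
bound for uniquely ergodic systems \cite{F}, and by submultiplicativity, there
is $0<\rho\le t/2$ such that for all large $N$
\begin{equation}\label{upper}
\|B_N(z)\|\le e^{\epsilon N},\qquad
\|\Lambda^2B_N(z)\|\le e^{(\epsilon-\gamma)N},\qquad|\Im z|\le2\rho .
\end{equation}
Decreasing $\rho$, we may assume that the top exponent of $B(\cdot+iy)$ is at
least $-\epsilon$ for $|y|\le\rho$. Fix an integer $K\ge1$ with
$e^{\epsilon K}\ge\sup\|B\|\cdot\sup\|B^{-1}\|$, the suprema being taken over
$|\Im z|\le\rho$. Let
\[
F_N=\{z:\ |\Im z|\le\rho,\ \|B_N(z)\|<e^{-\delta N}\}.
\]

\begin{lemma}\label{cartan}
If $q=q_j$ is large and $N\ge Kq$, then $F_N$ is covered by finitely many open
discs whose radii add up to at most $Cq^{-4}$, with $C$ independent of $j$
and $N$.
\end{lemma}

\begin{proof}
On each circle $\Im z=y$ with $|y|\le\rho$, the mean of $\ln\|B_N\|$ is at
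least $-\epsilon N$. So the circle contains a point where
$\|B_N\|\ge e^{-\epsilon N}$. Since
$B_N(z+\alpha)=B(z+N\alpha)B_N(z)B(z)^{-1}$, we have
$\|B_N\|\ge e^{-2\epsilon N}$ at the first $q$ points of its orbit. Hence the
strip $|\Im z|\le\rho$ is covered by $O(q^2)$ discs $D(z_0,4/q)$ with
$|\Im z_0|\le\rho$ and $\|B_N(z_0)\|\ge e^{-2\epsilon N}$.

Fix one of them. Choose unit vectors $\xi,\eta$ such that
$f(z)=\xi^*B_N(z)\eta$ satisfies $|f(z_0)|\ge e^{-2\epsilon N}$. We have
$|f|\le e^{\epsilon N}$ on $D(z_0,\rho)$. Let $a_1,\dots,a_\nu$ be the zeros
of $f$ in $D(z_0,8/q)$. By Jensen's formula,
\[
\nu\le\frac{3\epsilon N}{\ln(\rho q/8)}\le\frac{4\epsilon N}{\ln q}.
\]
Write $f=f_1f_2$, where $f_1$ is the Blaschke product for $D(z_0,8/q)$ with
these zeros. The function $\epsilon N-\ln|f_2|$ is harmonic and nonnegative
in that disc, and is at most $3\epsilon N$ at $z_0$. By Harnack's inequality,
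$|f_2|\ge e^{-8\epsilon N}$ on $D(z_0,4/q)$. On the same disc, each factor of
$f_1$ has modulus at least $q|z-a_i|/12\ge|z-a_i|$. By Cartan's lemma
\cite{L}, outside discs whose radii add up to $O(q^{-6})$ we have
\[
\prod_i|z-a_i|\ge q^{-6\nu}\ge e^{-24\epsilon N}.
\]
There $|f|\ge e^{-32\epsilon N}=e^{-\delta N}$. Now sum over the $O(q^2)$
centers.
\end{proof}

Let $n_i=Kq_i$ and consider the scales
\[
\NN_i=\{2^sn_i:\ s\ge0,\ 2^sq_i<q_{i+1}\}.
\]
Consecutive elements $N<N'$ of $\bigcup_{i\ge j}\NN_i$ satisfy $N'\le2N$.
There may be too many scales in $\NN_i$ to apply Lemma \ref{cartan} to each
one. Call $2^sn_i\in\NN_i$ \emph{short} if $2^s\le q_{i+1}e^{-2\gamma n_i}$,
and \emph{long} otherwise. There are $O(q_i)$ long scales in $\NN_i$.

Let $\DD_j$ consist of the discs given by Lemma \ref{cartan}, with $q=q_i$,
which cover the sets
\[
F_{2n_i}+n_i\alpha,\qquad F_N,\qquad F_N+N\alpha,
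\]
for all $i\ge j$ and all long $N\in\NN_i$. Their radii add up to
$O(\sum_{i\ge j}q_i^{-3})$, which is at most $q_j^{-2}$ for large $j$. For
$z\in G_j$ and $i\ge j$ we have
\begin{equation}\label{pair}
\|B_{n_i}(z)B_{n_i}(z-n_i\alpha)\|\ge e^{-2\delta n_i}.
\end{equation}

\begin{lemma}\label{lower}
If $j$ is large, $z\in G_j$, $i\ge j$ and $N\in\NN_i$, then both $B_N(z)$ and
$B_N(z-N\alpha)$ have norm at least $e^{-3\delta N}$.
\end{lemma}

\begin{proof}
For long scales this holds by construction. Let $N=2^sn$ be short, where
$n=n_i$. Put $M_l=B_n(z+ln\alpha)$ for $|l|\le2^s$. The two matrices in the
statement are products of $2^s$ of the $M_l$. The number $ln\alpha$ is within
$Ke^{-2\gamma n}$ of an integer, so \eqref{upper} and Cauchy's estimate give
$\|M_l-M_0\|\le e^{-\gamma n}$. By \eqref{pair},
$\|M_0^2\|\ge\frac12e^{-2\delta n}$.

In particular $\sigma=\|M_0\|$ lies between $\frac12e^{-\delta n}$ and
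$e^{\epsilon n}$. By \eqref{upper}, the second singular value of $M_0$ is at
most $2e^{(\epsilon+\delta-\gamma)n}$. So there are unit vectors $u,v$ with
\[
\|M_l-\sigma uv^*\|\le e^{-50\delta n},\qquad|l|\le2^s .
\]
Let $\kappa=|v^*u|$. The bound on $\|M_0^2\|$ gives
$\sigma^2\kappa\ge\frac13e^{-2\delta n}$. Hence $\kappa\ge e^{-3\delta n}$ and
$\sigma\kappa\ge2e^{-3\delta n}$.

Suppose that $|v^*\xi|\ge\kappa|\xi|/2$. Then
$M_l\xi=\sigma(v^*\xi)(u+\eta)$, where
$|\eta|\le2e^{-50\delta n}/(\sigma\kappa)\le\kappa/4$. So $M_l\xi$ satisfies
the same cone condition, and
\[
|v^*M_l\xi|\ge\tfrac34\sigma\kappa|v^*\xi|\ge e^{-3\delta n}|v^*\xi| .
\]
Iterating from $\xi=v$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{good}}

Let $z\in G_j$ and $N\in\bigcup_{i\ge j}\NN_i$. By Lemma \ref{lower} and
\eqref{upper}, the second singular values of $B_N(z)$ and $B_N(z-N\alpha)$ are
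at most $e^{-96\delta N}$. Let $v_N(z)$ be the most expanded direction of
$B_N(z)$. Let $u_N(z)$ be the image under $B_N(z-N\alpha)$ of its most
expanded direction. Both are continuous functions on $G_j$.

If a matrix $M$ has singular values $\sigma_1>\sigma_2\ge\cdots$, the sine of
the angle between the most expanded directions of $M$ and $M'M$ is at most
$\sigma_2\|M'\|/\|M'M\|$. Indeed, a most expanded unit vector of $M'M$ has the
form $M^*\xi$ with $|\xi|\le\|M'\|/\|M'M\|$. Apply this to consecutive scales
$N<N'\le2N$, and likewise to the adjoint matrices. We find that the angle
between $v_N$ and $v_{N'}$, and the angle between $u_N$ and $u_{N'}$, are at
most
\[
Ce^{(-96\delta+\epsilon+6\delta)N}\le e^{-50\delta N}.
\]
So $u_N$ and $v_N$ converge uniformly on $G_j$. The limits $u$ and $v$ are
continuous, and are within $Ce^{-50\delta n}$ of $u_n$ and $v_n$, where
$n=n_j$.

Represent directions by unit vectors. By \eqref{pair},
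\[
e^{-2\delta n}\le e^{2\epsilon n}|v_n^*u_n|+3e^{(\epsilon-96\delta)n},
\]
and hence $|v^*u|\ge e^{-3\delta n}$. The projection $uv^*/(v^*u)$ is
therefore continuous on $G_j$, with norm at most $e^{3\delta Kq_j}$.

It remains to identify this projection. As $N\to\infty$, $u_N(z)$ tends to the
top direction of $B$, and $v_N(z)^\perp$ tends to the complementary invariant
hyperplane. This holds at every nonreal $z$ by domination, and at almost every
real $z$ by the Oseledets theorem.\qed

\subsection{Gluing across the real axis}

We now prove Theorem \ref{analytic}. Apply Proposition \ref{good} to each
$k\in\KK$. Take the smallest $\rho$, let $\DD_j$ be the union of the families
of discs, and define $G_j$ accordingly. The radii add up to $O(q_j^{-2})$, and
$\|P\|\le e^{C_1q_j}$ at the nonreal points of $G_j$.

Outside a set of $x\in\T$ of measure $O(q_j^{-2})$, the vertical segment
through $x$ lies in $G_j$. Letting $j\to\infty$, we obtain
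\begin{equation}\label{radial}
\lim_{y\to0}P(x+iy)=P(x)\qquad\text{for almost every }x .
\end{equation}
We will show that the convergence also holds in $L^1$. The two sides are
treated in the same way, so we work in $S=\{0<\Im z<\rho/2\}$.

Let $\chi_j(x)$ be the number of discs of $\DD_j$ whose projection to $\T$
contains $x$. Let $\phi_j$ be the Poisson integral, in the upper half-plane,
of the periodic function $\chi_j$. Since $\int_\T\chi_j=O(q_j^{-2})$,
\begin{equation}\label{small}
\lim_{j\to\infty}q_j\phi_j(z)=0\qquad\text{for each }z\in S .
\end{equation}

\begin{lemma}\label{fill}
If $z\in S$ and $\phi_j(z)\le1/20$, then $\|P(z)\|\le e^{C_1q_j}$.
\end{lemma}

\begin{proof}
Lift the discs to $\C$ and write $z=x+iy$. The Poisson kernel is at least
$1/(2\pi y)$ on $[x-y,x+y]$, so
\[
\int_{x-y}^{x+y}\chi_j\le\frac{\pi y}{10}<\frac y2 .
\]
A disc which meets $D(z,y/2)$ must project inside $[x-y,x+y]$, for otherwise
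it would contribute at least $y/2$ to the integral. Hence the diameters of all
such discs add up to less than $y/2$. So some circle centered at $z$, of
radius less than $y/2$, is contained in $G_j$. Now use the maximum principle.
\end{proof}

The function $g=\ln^+\|P\|$ is continuous and subharmonic on $S$. Let $C_2$ be
its maximum on $\Im z=\rho/2$. Let $\psi$ be $C_2$ plus the Poisson integral
of the integrable function $\ln^+\|P(x)\|$. Define on $S$
\[
g_j=\begin{cases}
\max\{0,\ g-\psi-20C_1q_j\phi_j\}&\text{where }\phi_j<1/20,\\
0&\text{elsewhere.}
\end{cases}
\]
By Lemma \ref{fill}, the first expression vanishes where $\phi_j=1/20$, and
$0\le g_j\le C_1q_j$. So $g_j$ is continuous, subharmonic and bounded. It tends
to $0$ at the top of $S$. By \eqref{radial}, it also tends to $0$ at the
bottom along almost every vertical line. The mean of $g_j$ over $\Im z=y$ is
thus a nonnegative convex function of $y$ which tends to $0$ at both ends.
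Hence $g_j=0$.

Letting $j\to\infty$ and using \eqref{small}, we get $g\le\psi$ on $S$. By
Jensen's inequality, $\|P\|$ is at most $e^{C_2}$ times the Poisson integral
of $\max\{1,\|P(x)\|\}$. This last function is integrable by hypothesis. So
the functions $P(\cdot+iy)$ are uniformly integrable, and \eqref{radial} holds
in $L^1$.

By Cauchy's theorem, it follows that the coefficients
\[
\int_\T P(x+iy)e^{-2\pi il(x+iy)}\,dx,\qquad l\in\Z,
\]
do not depend on $y\in[-t,t]$. So $P$ has the same Fourier series above, below
and on the real axis. This series converges on the whole strip, and its sum is
the required holomorphic function.\qed

\section{Decoupling of the extended channels: proof of Theorem \ref{main}}
\label{sec:main}

\subsection{The spectral density as an invariant metric}

Let $\Gamma u=(u_0,u_{-1})$. Let $\Pi_x$ be the spectral resolution of $H_x$,
and let $\mu_x=\Gamma\Pi_x\Gamma^*$. This is a measure with values in the real
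positive semidefinite matrices, and its total trace is $2m$. Let $w(E,x)$ be
its symmetric derivative with respect to Lebesgue measure. The range of
$\Gamma^*$ is cyclic for $H_x$, so the rank of $w(\cdot,x)$ is the
multiplicity function of the absolutely continuous part of $H_x$.

Put $\Gamma_nu=(u_n,u_{n-1})$. The identity $H_x\Pi_x(dE)=E\,\Pi_x(dE)$ gives
\begin{equation}\label{transport}
\Gamma_n\Pi_x(dE)=A^E_n(x)\Gamma\Pi_x(dE).
\end{equation}
In particular $\mu_{x+\alpha}(dE)=A^E(x)\mu_x(dE)A^E(x)^T$. By the
Kotani--Simon theorem and Fubini's theorem, there is a set $Z_r'$ of full
measure in $Z_r$ such that, for $E\in Z_r'$, the function $w=w(E,\cdot)$ is
integrable on $\T$ and satisfies almost everywhere
\begin{equation}\label{cov}
\operatorname{rank}w(x)=2r,\qquad w(x+\alpha)=A^E(x)w(x)A^E(x)^T .
\end{equation}

Fix $E\in Z_r'$, and write $A=A^E$ and $P=P^E$. For $\xi\in\Ran w(x)$ put
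\[
|\xi|_x=\min\{|\eta|:\ w(x)^{1/2}\eta=\xi\}.
\]
By \eqref{cov}, this norm is invariant: $|A(x)\xi|_{x+\alpha}=|\xi|_x$.

\begin{lemma}\label{integrable}
There is $C>0$ such that, for almost every $x$, we have
$\Ran w(x)=\Ran P(x)$ and $\|P(x)\|\le C\|w(x)\|$, and
\begin{equation}\label{norms}
|\xi|\le\|w(x)\|^{1/2}|\xi|_x,\qquad|\xi|_x\le C\|w(x)\|^{1/2}|\xi|,
\qquad\xi\in\Ran P(x).
\end{equation}
\end{lemma}

\begin{proof}
The first inequality in \eqref{norms} is clear for $\xi\in\Ran w(x)$. By the
ergodic theorem, $\|w(x+n\alpha)\|=o(|n|)$ as $n\to\pm\infty$. So vectors in
$\Ran w(x)$ grow subexponentially in both directions of time, and they belong
to $\Ran P(x)$. The dimensions agree, so the two spaces are equal.

A neutral vector is $J$-orthogonal to each of the other Oseledets spaces,
because the symplectic product is invariant and tends to zero in one direction
of time. Counting dimensions, we see that $X=wJ$ has the same range and the
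same kernel as $P$. By \eqref{cov}, $X(x+\alpha)=A(x)X(x)A(x)^{-1}$. By
ergodicity, the characteristic polynomial of $X$ is almost everywhere
constant. It has the form $s^{2m-2r}p(s)$ with $p(0)\ne0$. By the
Cayley--Hamilton theorem on $\Ran P$,
\[
P=1-p(X)/p(0)=X\tilde p(X)
\]
for a fixed polynomial $\tilde p$. With $\Omega=w^{1/2}Jw^{1/2}$, this reads
\[
P=w^{1/2}\,\tilde p(\Omega)\,w^{1/2}J .
\]
The matrix $\Omega$ is real and antisymmetric, and has the same eigenvalues as
$X$. So its norm is constant, and the remaining inequalities follow.
\end{proof}

If $r=m$ then $P=1$. Otherwise $P=P_{2m-k}-P_k$ with $k=m-r$, and Theorem
\ref{analytic} applies. In both cases we may now take $P$ to be analytic. It
is then defined, and invariant, at every phase.

\subsection{Neutral solutions are not square summable}

The invariant metric exists only almost everywhere. To reach every phase we
compare with a nearby typical orbit, as Avila and Krikorian do in \cite{AK}.

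\begin{lemma}\label{noeigen}
Let $E\in Z_r'$ and $x\in\T$. Every $\ell^2$ solution of $H_xu=Eu$ satisfies
$P(x)U_0=0$.
\end{lemma}

\begin{proof}
The sequence $\xi_n=P(x+n\alpha)U_n$ is a square summable orbit of the
cocycle. Suppose that $\xi_0\neq0$.

Let $f=1+\|w\|$. Fix a phase $x_*$ such that \eqref{cov} and Lemma
\ref{integrable} hold along its orbit and the Birkhoff averages of $f$
converge. For a large $q=q_j$, choose $x'=x_*+l\alpha$ with $0\le l<q$ within
$2/q$ of $x$. The numbers $f_n=f(x'+n\alpha)$ satisfy
\begin{equation}\label{birkhoff}
\sum_{n=0}^qf_n=O(q),\qquad\max_{0\le n\le q}f_n=o(q).
\end{equation}
Let $\xi_n'=P(x'+n\alpha)\xi_n$. As $P$ and $A$ are Lipschitz, we have
$|\xi_n'-\xi_n|\le C|\xi_n|/q$, and
\[
\xi'_{n+1}-A(x'+n\alpha)\xi_n'
=P(x'+(n+1)\alpha)\bigl(A(x+n\alpha)-A(x'+n\alpha)\bigr)\xi_n
\]
is a neutral vector of length at most $C|\xi_n'|/q$. Put
$a_n=|\xi_n'|_{x'+n\alpha}$. By \eqref{norms},
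\[
a_{n+1}\ge\bigl(1-C(f_n+f_{n+1})/q\bigr)a_n .
\]
By \eqref{birkhoff}, $a_n\ge ca_0$ for $0\le n\le q$, with $c>0$ independent
of $q$. Using \eqref{norms} again, we get $|\xi_n|^2\ge c'|\xi_0|^2/(f_0f_n)$.
By the Cauchy--Schwarz inequality and \eqref{birkhoff},
\[
\sum_{n=0}^q|\xi_n|^2\ge c''|\xi_0|^2\,\frac q{f_0}\longrightarrow\infty
\]
as $j\to\infty$. This is a contradiction.
\end{proof}

\subsection{Continuation in the energy}\label{continuation}

If $r=m$, Theorem \ref{main} follows from Lemma \ref{noeigen}, with $P=1$. So
let $k=m-r\ge1$. The matrices $A^E(z)$ are symplectic also for complex $E$
and $z$. Hence $k$-domination at a given height is equivalent to
$(2m-k)$-domination, and
\begin{equation}\label{dual}
1-P_{2m-k}=J^{-1}P_k^TJ .
\end{equation}
At such a height we write $P^u=P_k$, $P^c=P_{2m-k}-P_k$ and
$P^s=1-P_{2m-k}$.

Fix $t>0$ smaller than the width of analyticity of $V$. Whenever the cocycle
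is $k$-dominated at both heights $\pm t$, define
\begin{equation}\label{phi}
\Phi_l=\int_{\Im z=t}P^c(z)e^{-2\pi ilz}\,dz
-\int_{\Im z=-t}P^c(z)e^{-2\pi ilz}\,dz,\qquad l\in\Z,
\end{equation}
both integrals being taken over one period, from left to right. The $\Phi_l$
are holomorphic functions of $E$ on an open subset of $\C$. They all vanish if
and only if the values of $P^c$ on the two circles come from a single
holomorphic function on $|\Im z|\le t$.

Let $Y_t$ be the set of $E\in Z_r'$ for which $t$ is admissible. It is
measurable, since domination is open. By Theorem \ref{ajs}, the sets $Y_t$
with $t$ rational cover $Z_r'$. So almost every $E_0\in Z_r$ belongs to some
$Y_t$ and is a density point of it. Fix such $E_0$ and $t$, and a disc
$\Delta$ centered at $E_0$ on which domination at heights $\pm t$ persists.

By Lemma \ref{integrable} and Theorem \ref{analytic}, every $\Phi_l$ vanishes
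on $Y=Y_t\cap\Delta$. Since $Y$ accumulates at $E_0$, every $\Phi_l$ vanishes
on $\Delta$. Summing the common Fourier series, we obtain a holomorphic
function $P(E,z)$ on $\Delta\times\{|\Im z|<t\}$. For $E\in Y$, its
restriction to $\T$ is the neutral projection. So $P$ is real and satisfies
\eqref{dec} on $Y\times\T$. By analyticity the same is true on $I\times\T$,
where $I=\Delta\cap\R$. Together with Lemma \ref{noeigen}, this proves Theorem
\ref{main}.\qed

\begin{rem}\label{conserved}
Let $\iota:\C^m\to\C^{2m}$ be the inclusion of the first block. For
$f\in C_c^\infty(I)$ define
\[
(Q_xu)_n=\int f(E)\,\iota^TP(E,x+n\alpha)\,\Gamma_n\Pi_x(dE)u .
\]
Each row of $Q_x$ is a sum of $2m$ rows of operators $g(H_x)$, where $g$
ranges over a bounded family of smooth functions. By polynomial approximation,
the matrix elements of $Q_x$ decay faster than any power of the distance to
the diagonal. By \eqref{dec} and \eqref{transport},
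\[
(Q_xu)_n=\int f(E)\,\iota^TA_n^E(x)P(E,x)\,\Gamma\Pi_x(dE)u .
\]
The integrand solves the eigenvalue equation, so $Q_x$ commutes with $H_x$. By
Theorem \ref{main}, $Q_x$ annihilates every eigenfunction with eigenvalue in
$Y$. If instead $u$ is an absolutely continuous vector in $\Ran\Pi_x(Y)$, then
the density of $\Gamma\Pi_x(dE)u$ lies in $\Ran w(E,x)$. So for almost every
$x$ we have $Q_xu=f(H_x)u$ for all such $u$.
\end{rem}

\section{Instability of decoupling: proof of Theorem \ref{rare}}
\label{sec:rare}

The cocycle depends only on $V-E$. For fixed $k$ and $t<h$, we may therefore
regard the $\Phi_l$ of \eqref{phi} as holomorphic functions of $V-E$, defined
on an open subset of the complexification of $\VV_h$.

The next lemma plays the role that the Fermi golden rule plays for embedded
eigenvalues \cite{AHS}. The idea of deducing, from the vanishing of a
derivative, that invariant directions continue across the real axis is taken
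from the proof of the codimension theorem in \cite{A}.

\begin{lemma}\label{golden}
Suppose that $E_0\in Z_r$ is not partially hyperbolic for $V\in\VV_h$. Let
$k=m-r$ and let $t<h$ be admissible for $A^{E_0}$. Then the $\Phi_l$ do not
all vanish on a neighborhood of $V-E_0$ in $\VV_h$.
\end{lemma}

\begin{proof}
Suppose that they do. Then they also vanish on a complex neighborhood.

Say that a continuous function on the two circles $\Im z=\pm t$ \emph{extends}
if it is the boundary value of a function which is holomorphic between them.
Such functions form an algebra which is closed under uniform limits. By
assumption, $P^c$ extends for all potentials near $V$. So does its derivative
$\dot P^c$ in any direction $W$.

Write $A=A^{E_0}$, and let $\iota,\iota':\C^m\to\C^{2m}$ be the inclusions of
the two blocks. Replacing $V$ by $V+sW$ replaces $A$ by $A(1+sN)$, where
$N=\iota'W\iota^T$. Differentiating the invariance of $P^c$ at $s=0$ gives
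\[
\dot P^c(z)-A(z)^{-1}\dot P^c(z+\alpha)A(z)=P^c(z)N(z)-N(z)P^c(z).
\]
Multiply on the right by $P^c$, and on the left by $P^u$ or $P^s$. Iterating
forward in the first case and backward in the second, we obtain
\begin{align*}
(1-P^c)\dot P^cP^c(z)=
&-\sum_{n\ge0}A_n(z)^{-1}(P^uNP^c)(z+n\alpha)A_n(z)\\
&+\sum_{n<0}A_n(z)^{-1}(P^sNP^c)(z+n\alpha)A_n(z).
\end{align*}
By domination, both series converge exponentially fast on the two circles.

Take $W(z)=e^{2\pi ijz}W_0$, where $j\in\Z$ and $W_0$ is a constant complex
symmetric matrix. The right hand side becomes
$e^{2\pi ijz}\sum_ne^{2\pi inj\alpha}T_n(z)$, where the $T_n$ do not depend on
$j$ and
\[
T_0=-P^u\iota'W_0\iota^TP^c .
\]
So $\sum_ne^{2\pi in\theta}T_n$ extends for every $\theta\in\alpha\Z$, and by
density for every $\theta\in\T$. Averaging over $\theta$, we find that $T_0$
extends. By uniqueness, the extension is given by the same formula throughout
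$0<|\Im z|\le t$.

We also know that $P^c$ is holomorphic on the whole strip. The matrix
$\iota^TP^c$ does not vanish identically. If it did, then
$\iota'^TP^c(z+\alpha)A(z)=\iota'^TA(z)P^c(z)=\iota^TP^c(z)$ would vanish too,
and $P^c$ would be zero. Let $\xi(z)$ be a nonzero column of $\iota^TP^c$.
Complex symmetric matrices can send a given nonzero vector to any vector. So
there are symmetric $W_1,\dots,W_m$ such that the determinant of
$(W_1\xi,\dots,W_m\xi)$ is not identically zero. Taking $W_0=W_1,\dots,W_m$ in
turn, we conclude that $P^u\iota'$ is meromorphic across $\T$. Since
$A\iota'=-\iota$, so is $P^u(z+\alpha)\iota=-A(z)P^u(z)\iota'$.

Thus $P^u$ is meromorphic across $\T$. Its poles on $\T$ form a finite set
which is invariant under an irrational rotation, so there are none. By
Corollary \ref{criterion}, $A$ is $k$-dominated. Hence it has three continuous
invariant bundles, with positive, zero and negative exponents. By unique
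ergodicity, the first is uniformly expanded and the last is uniformly
contracted \cite{F}. So $E_0$ is partially hyperbolic, a contradiction.
\end{proof}

We can now prove Theorem \ref{rare}. Let $V$ be degenerate, with energy
$E_0\in Z_r$ and decoupling $P$. Choose a rational admissible $t<h$ so small
that $P(E,z)$ is holomorphic for $E$ near $E_0$ and $|\Im z|\le t$. By Theorem
\ref{analytic}, $P(E_0,z)=P^c(z)$ on the circles $\Im z=\pm t$.

The same equality holds for $E$ near $E_0$. Indeed, on these circles
$P(E,\cdot)$ is a continuous endomorphism which commutes with the cocycle. Its
off-diagonal blocks in the dominated splitting are invariant, and are
contracted in one direction of time, so they vanish. Thus $P(E,\cdot)$ and
$P^c$ are commuting projections which are close to each other, and so they are
equal. It follows that
\[
\Phi_l(V-E)=0\qquad\text{for all $l$ and all real $E$ near $E_0$.}
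\]

The space $\VV_h$ is separable. From a fixed countable basis of balls, choose
a ball $\mathcal B\ni V-E_0$ contained in the domain of the $\Phi_l$. By Lemma
\ref{golden}, the real or imaginary part $\varphi$ of some entry of some
$\Phi_l$ is not identically zero on $\mathcal B$. For a rational $E_1$ near
$E_0$, the potential $V-E_1$ lies in $\mathcal B$ and is a zero of $\varphi$.
There are only countably many choices of $(r,t,\mathcal B,\varphi,E_1)$.

Finally, the zero set of $\varphi$ in $\mathcal B$ is covered by countably
many hypersurfaces. To see this, consider $\varphi$ and its iterated
derivatives along the vectors of a countable dense set. By analyticity they
cannot all vanish at one point. So at each zero of $\varphi$, one of these
functions vanishes and has nonzero differential.\qed

\appendix

\section{Cosine potentials of rank one}

We prove the Example Theorem. Put $\zeta=e^{2\pi iz}$ and
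$R=(\iota b)(\iota b)^T$. Then
\[
A^E(z)=A_*-\lambda(\zeta+\zeta^{-1})R,\qquad
A_*=\begin{pmatrix}E-V_0&-1\\1&0\end{pmatrix}.
\]
Suppose that $V$ is degenerate. Then some $E\in Z_r$ is not partially
hyperbolic and has an analytic neutral projection. Let $k=m-r\ge1$. The
cocycle $A^E$ is not $k$-dominated, so $\lambda\neq0$.

\begin{lemma}\label{allheights}
The cocycle $A^E(\cdot+iy)$ is $k$-dominated for every $y\ne0$, and $P_k(z)$
stays bounded as $|\Im z|\to\infty$.
\end{lemma}

\begin{proof}
Since $A^E$ is real on $\T$, the function $L^k$ is even, and it is enough to
consider $y>0$. As $R$ has rank one, $\Lambda^kA^E$ is an affine function of
$\zeta+\zeta^{-1}$. So $L^k(y)\le2\pi y+O(1)$. By Theorem \ref{ajs} and
\eqref{det}, $L^k$ is not affine near $0$, and its slope just to the right of
$0$ lies in $2\pi\Z$. This slope is therefore at least $2\pi$. By convexity,
\[
L^k(y)=L^k(0)+2\pi y,\qquad y\ge0 .
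\]
The gap between the $k$-th and $(k+1)$-st exponents at height $y$ is
$2L^k-L^{k-1}-L^{k+1}$, where $L^0=0$. It is concave and nonnegative on
$[0,\infty)$, so it is never smaller than its value at $0$, which is positive.
Theorem \ref{ajs} now gives domination for all $y>0$.

The matrix $B=\zeta\Lambda^kA^E$ is a polynomial in $\zeta$. As $y\to\infty$,
the cocycles $B(\cdot+iy)$ converge to a constant matrix $B_\infty$. Their top
exponent is $L^k(0)$, and their first gap is bounded below. By continuity of
the exponents, $B_\infty$ has a simple eigenvalue which is larger in modulus
than all the others. This constant cocycle is $1$-dominated, so the top
projections $\Lambda^kP_k$ converge as $y\to\infty$. Hence $P_k$ stays
bounded.
\end{proof}

By Lemma \ref{allheights}, every $t>0$ is admissible. By Theorem
\ref{analytic}, the neutral projection $P$ is then a holomorphic function of
$\zeta\in\C\setminus\{0\}$. By Lemma \ref{allheights} and \eqref{dual} it is
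bounded, so it is constant.

A constant invariant projection commutes with every $A^E(z)$, hence with $A_*$
and with $R$. Since it commutes with $R$, it has $\iota b$ as an eigenvector.
This vector is cyclic for $A_*$. Indeed,
$A_*+A_*^{-1}=\mathrm{diag}(E-V_0,E-V_0)$, so the invariant subspace generated
by $\iota b$ contains $\iota(\C^m)$, and $\iota(\C^m)$ and $A_*\iota(\C^m)$
together span $\C^{2m}$. So $P$ is a multiple of the identity. This is
impossible, because its rank is $2r$ and $0<r<m$.\qed

\begin{thebibliography}{LCGG}

\bibitem[AHS]{AHS} S. Agmon, I. Herbst, E. Skibsted, \emph{Perturbation of
embedded eigenvalues in the generalized $N$-body problem}, Comm. Math. Phys.
122 (1989), 411--438.

\bibitem[A]{A} A. Avila, \emph{Global theory of one-frequency Schr\"odinger
operators}, Acta Math. 215 (2015), 1--54.

\bibitem[AD]{AD} A. Avila, D. Damanik, \emph{Absolute continuity of the
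integrated density of states for the almost Mathieu operator with non-critical
coupling}, Invent. Math. 172 (2008), 439--453.

\bibitem[AFK]{AFK} A. Avila, B. Fayad, R. Krikorian, \emph{A KAM scheme for
$\mathrm{SL}(2,\R)$ cocycles with Liouvillean frequencies}, Geom. Funct. Anal.
21 (2011), 1001--1019.

\bibitem[AJS]{AJS} A. Avila, S. Jitomirskaya, C. Sadel, \emph{Complex
one-frequency cocycles}, J. Eur. Math. Soc. 16 (2014), 1915--1935.

\bibitem[AK]{AK} A. Avila, R. Krikorian, \emph{Reducibility or nonuniform
hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164
(2006), 911--940.

\bibitem[BL]{BL} J. Bochi, P. Lessa, \emph{On the distribution of the angle
between Oseledets spaces}, arXiv:2503.04612.

\bibitem[BJ]{BJ} J. Bourgain, S. Jitomirskaya, \emph{Continuity of the
Lyapunov exponent for quasiperiodic operators with analytic potential},
J. Stat. Phys. 108 (2002), 1203--1218.

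\bibitem[F]{F} A. Furman, \emph{On the multiplicative ergodic theorem for
uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33
(1997), 797--815.

\bibitem[GJY]{GJY} L. Ge, S. Jitomirskaya, J. You, \emph{Kotani theory, Puig's
argument, and stability of The Ten Martini Problem}, arXiv:2308.09321.

\bibitem[GS]{GS} M. Goldstein, W. Schlag, \emph{H\"older continuity of the
integrated density of states for quasi-periodic Schr\"odinger equations and
averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001),
155--203.

\bibitem[JL]{JL} V. Jak\v si\'c, Y. Last, \emph{Spectral structure of Anderson
type Hamiltonians}, Invent. Math. 141 (2000), 561--577.

\bibitem[J]{J} S. Jitomirskaya, \emph{Metal-insulator transition for the
almost Mathieu operator}, Ann. of Math. 150 (1999), 1159--1175.

\bibitem[KS]{KS} S. Kotani, B. Simon, \emph{Stochastic Schr\"odinger operators
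and Jacobi matrices on the strip}, Comm. Math. Phys. 119 (1988), 403--429.

\bibitem[L]{L} B. Ya. Levin, \emph{Lectures on entire functions}, Transl. Math.
Monogr. 150, Amer. Math. Soc., 1996.

\bibitem[LD]{LD} X. Li, S. Das Sarma, \emph{Mobility edge and intermediate
phase in one-dimensional incommensurate lattice potentials}, arXiv:1808.05954.

\bibitem[LCGG]{LCGG} X. Lin, X. Chen, G.-C. Guo, M. Gong, \emph{The general
approach to the critical phase with coupled quasiperiodic chains},
arXiv:2209.03060.

\bibitem[M]{M} N. F. Mott, \emph{Electrons in disordered structures}, Adv.
Phys. 16 (1967), 49--144.

\bibitem[RD]{RD} M. Rossignolo, L. Dell'Anna, \emph{Localization transitions
and mobility edges in coupled Aubry-Andr\'e chains}, arXiv:1804.03086.

\bibitem[SMC]{SMC} S. Sil, S. K. Maiti, A. Chakrabarti, \emph{Metal-insulator
transition in an aperiodic ladder network: an exact result}, arXiv:0801.2670.

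\bibitem[WXZ]{WXZ} Z. Wang, D. Xu, Q. Zhou, \emph{Subordinacy theory for
long-range operators: hyperbolic geodesic flow insights and monotonicity
theory}, arXiv:2506.23098.

\end{thebibliography}

\end{document}
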